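# The sample complexity of the sparse Fourier transform in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Θ(min{N, k log N}) samples are necessary and sufficient for the k-sparse Fourier transform with the ℓ∞/ℓ₂ guarantee, on every abelian group of order N. The best previous dimension-free upper bound was O(k log k log N). The optimal bound is attained by i.i.d. samples, by an adaptive algorithm running in time poly(k log N), and by a nonadaptive algorithm running in time k^{O(log log k)} polylog N. No noise estimate or bound on the dynamic range is needed. The lower bound holds for adaptive algorithms.

## 1. Problem and results

Let $G=\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_d}$, with all $q_i\ge2$, and let $N=|G|$. Write $e(s)=e^{2\pi is}$ and $\chi_\xi(t)=e(\sum_i\xi_it_i/q_i)$. For $v\in\mathbb C^G$ put $f_v=\sum_\xi v_\xi\chi_\xi$, so that $\mathbb E_t|f_v(t)|^2=\|v\|^2$. Vector norms are Euclidean unless marked. Norms and inner products of functions use probability measure.

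An algorithm samples $f_x$ for a fixed, unknown $x$. Let $\sigma_k(x)$ be the norm of $x$ outside its $k$ largest entries. The **ℓ∞/ℓ₂ guarantee** is
$$\|\hat x-x\|_\infty\le\sigma_k(x)/\sqrt k.\tag{1}$$
The weaker **ℓ₂/ℓ₂ guarantee** is $\|\hat x-x\|\le C\sigma_k(x)$. As in [CL26], time counts exact arithmetic operations. In asymptotic bounds, logarithms are taken to be at least 1.

### Previous results

| Work | Groups | Samples | Time |
|---|---|---|---|
| Indyk–Kapralov [IK14] | $\mathbb Z_{2^a}^d$ | $2^{O(d\log d)}k\log N$ | $\tilde O(N)$ |
| Kapralov [K17] | $\mathbb Z_{2^a}$ | $O(k\log N)$ | $k\,\mathrm{polylog}\,N$ |
| Amrollahi et al. [AZKK19] | $\mathbb Z_2^d$ | $O(k\log N(\log\log N)^2)$ | $\mathrm{poly}(k\log N)$ |
| Nakos–Song–Wang [NSW19] | all | $O(k\log k\log N)$ | $O(N\log^3N\log k)$ |
| Cheraghchi–Lyu [CL26] | $\mathbb Z_{b^a}^d$, $b$ fixed | $O(k\log k\log N)$ | $\mathrm{poly}(k\log N)$ |

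The second and third rows give ℓ₂/ℓ₂. To obtain (1), both [NSW19] and [CL26] need an estimate of $\sigma_k(x)$, and [NSW19] also assumes polynomial dynamic range. Cheraghchi and Lyu pose three questions: to remove the $\log k$ gap, to improve the accuracy dependence for $O(k)$-sparse output, and to handle groups with large prime factors.

Restricted isometry of random rows cannot close the gap. It holds with $O(k\log k\log(N/k))$ rows [BIK26], and that is sharp for $\mathbb Z_2^d$ over a wide range of $k$ [BLLMR19].

The known ℓ₂/ℓ₂ lower bounds are $\Omega(k\log(N/k))$ for nonadaptive algorithms [PW11] and $\Omega(k\log(N/k)/\log\log N)$ for adaptive ones [HIKP12].

### New results

**Theorem 1.** For every $G$ and $1\le k\le N$ there are algorithms with the following worst-case costs. Each receives no information about $x$ other than samples. Each outputs a $5k$-sparse $\hat x$ that satisfies (1) with probability at least $0.99$. All constants are absolute.

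| | Sampling | Samples | Time |
|---|---|---|---|
| A | i.i.d. uniform | $O(k\log N)$ | $\mathrm{poly}(N)$ |
| B | adaptive | $O(k\log N)$ | $\mathrm{poly}(k\log N)$ |
| C | nonadaptive | $O(k\log N)$ | $k^{O(\log\log k)}\,\mathrm{polylog}\,N$ |
| D | nonadaptive | $O(k\log N+k\log^2k\,(\log\log k)^2)$ | $\mathrm{poly}(k\log N)$ |

On groups of bounded exponent, C runs in time $\mathrm{poly}(k\log N)$.

Algorithm A has failure probability $\delta$ with $O(k\log(N/\delta))$ samples. If an additive error $2^{-I}\|x\|$ is allowed in (1), it runs in time $O(N(I+\log(N/\delta))^3)$, with a sample count independent of $I$.

**Theorem 2.** Consider any adaptive algorithm with success probability at least $2/3$, on any $G$ with $N\ge4$.

(a) Guarantee (1) requires $\Omega(\min\{N,k\log N\})$ samples.

(b) For $k\le N/32$, the ℓ₂/ℓ₂ guarantee requires $\Omega_C(k\log(N/k))$ samples.

Reading all $N$ values is always possible, so these theorems determine the sample complexity of (1) for every $G$ and $k$.

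**Corollary.** For $0<\varepsilon\le 1$, algorithms A, B and C give a $2k$-sparse output with squared error at most $(1+\varepsilon)\sigma_k(x)^2$ from $O((k/\varepsilon)\log N)$ samples.

*Proof.* Use sparsity $\min\{N,\lceil10k/\varepsilon\rceil\}$. The coordinatewise error $\Delta$ then satisfies $10k\Delta^2\le\varepsilon\sigma_k(x)^2$. Assume $2k\le N$, since otherwise $\Delta=0$.

Let $U$ index the $2k$ largest entries of $\hat x$, and $H$ the $k$ largest of $x$. Put $h=|H\setminus U|\le k$ and $c=\min_{U\setminus H}|x_\xi|$. Entries of $x$ on $H\setminus U$ have modulus at most $c+2\Delta$. Hence
$$\|x-\hat x_U\|^2-\sigma_k(x)^2\le2k\Delta^2+h(c+2\Delta)^2-(h+k)c^2\le10k\Delta^2.\qquad∎$$

**What remains open.** We do not obtain nonadaptivity, time $\mathrm{poly}(k\log N)$ and $O(k\log N)$ samples simultaneously in all cases. We obtain all three for groups of bounded exponent, and for every group when $\log k\le\sqrt{\log N}/\log\log N$.

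### Method and credit

A related method is compression-based gradient descent, due to Beygi, Jalali, Maleki and Mitra [BJMM17]. They follow each gradient step by a projection onto a codebook. All iterates then lie in one small fixed family, so one concentration event covers them all, and the measurements can be reused indefinitely.

With $O(k\log N)$ random Fourier samples, the family of all sparse vectors is too large for this argument. In the same spirit, we prove bounds that hold uniformly over the vectors supported on the $2k$ largest frequencies of $x$, a family unknown to the algorithm. We use such a bound once to fit coefficients (Section 2) and once to reuse the isolating randomness (Section 6).

The outer loop in Section 3 follows [CL26]: grow a support, refit on a reused sample, and sum the search costs geometrically. Their loop with exhaustive search would already give a version of A with constant success probability and a supplied tail estimate, although their stated bounds do not include it. Their sublinear search costs $O(n\log n\log N)$ samples at relative threshold $n^{-1/2}$. The main new ingredients here are sublinear searches costing $O(n\log N)$ on every group, and the tight adaptive lower bound.

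We also borrow residual trimming from robust regression [BJK15], prefix search from [GL89, KM93, AGS03], and the guessing of a character on subset sums from Rackoff's proof of the Goldreich–Levin theorem.

Besides standard scalar inequalities, we use the matrix Chernoff bound [T12]. If independent positive semidefinite $p\times p$ matrices have norm at most $\kappa$ and their sum has mean $\mathrm{Id}$, then for $\epsilon\le1$ the sum is within $\epsilon$ of $\mathrm{Id}$ in operator norm except with probability $2pe^{-\epsilon^2/(3\kappa)}$.

## 2. Projected gradient descent on one reused sample

Let $s=\lceil6\ln(8k/\delta)\rceil$ and $m=2\cdot10^4ks$. Draw uniform $t_1,\dots,t_m\in G$. Set $(Av)_i=f_v(t_i)/\sqrt m$ and $y=Ax$.

For an estimate $z$, let $Q(z)$ index the $s$ largest entries of $y-Az$ in modulus. Let $\tilde v(z)$ be $y-Az$ with those entries zeroed, and put $\rho(z)=2\|\tilde v(z)\|$.

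The procedure $\mathrm{Fit}(T)$ starts at $z=0$ and has two variants.

* **Gradient variant.** Repeat $z\leftarrow z+(A^*\tilde v(z))_T$ for $I$ steps. Set $\epsilon_0=2^{-I}\|x\|$.
* **Exact variant.** Repeat $s^2+1$ times: replace $z$ by a minimizer of $\|(y-Az')_{Q(z)^c}\|$ over $z'$ supported in $T$. Set $\epsilon_0=0$.

The gradient variant gives the last claim of Theorem 1. The other claims use the exact variant.

**Lemma 3.** Fix $S$ with $|S|\le2k$. With probability at least $1-\delta$, both of the following hold.

(a) Every $z$ supported in $S$ with $\|x-z\|\ge20\|x_{S^c}\|$ satisfies $\|x-z\|\le\rho(z)\le3\|x-z\|$.

(b) Every $T\subseteq S$ satisfies $\|x-\mathrm{Fit}(T)\|\le16\|x_{T^c}\|+\epsilon_0$.

*Proof.* Put $\lambda=\|x_{S^c}\|$. By matrix Chernoff, $\|A_S^*A_S-\mathrm{Id}\|\le0.01$ except with probability $4ke^{-s/3}$.

If $\lambda>0$, the independent variables $\min\{1,s|(Ax_{S^c})_i|^2/(2\lambda^2)\}$ have total mean at most $s/2$. Their sum is at most $s$ except with probability $e^{-s/6}$. Separating the terms equal to 1 gives
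$$Ax_{S^c}=p+o,\qquad\|p\|\le2\lambda,\qquad\operatorname{supp}o\subseteq O,\quad|O|=s.$$
This is trivial if $\lambda=0$. The two failure probabilities sum to at most $\delta$. The rest of the proof is deterministic.

Let $z$ be supported in $S$. Write $u=x_S-z$, $Q=Q(z)$ and $v=y-Az=Au+p+o$. Any $s$ entries of $Au$ have norm at most $\sqrt{2ks/m}\,\|u\|=0.01\|u\|$. The choice of $Q$ gives $\|v_{O\setminus Q}\|\le\|v_{Q\setminus O}\|$. Therefore
$$\|o_{Q^c}\|\le\|(Au+p)_{Q\setminus O}\|+\|(Au+p)_{O\setminus Q}\|\le0.02\|u\|+4\lambda,\tag{2}$$
and consequently
$$\|\tilde v(z)-Au\|\le0.03\|u\|+6\lambda.\tag{3}$$
Since $\|u\|\le\|x-z\|\le\|u\|+\lambda$, the numbers $\|\tilde v(z)\|$ and $\|x-z\|$ differ by at most $0.04\|x-z\|+7\lambda$. This proves (a).

For (b), put $\beta=\|x_{T^c}\|\ge\lambda$. A gradient step gives $x_T-z^+=(u-A^*\tilde v(z))_T$. By (3), this has norm at most $0.05\|u\|+7\lambda$. Thus
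$$\|x-z^+\|\le0.05\|x-z\|+8\beta,$$
which proves (b) for the gradient variant.

For the exact variant, put $\omega=\|o_{Q(z)^c}\|$. After deleting the rows $Q$, the least singular value of $A_T$ is at least $0.98$. Also $\|Ax_{S\setminus T}+p\|\le3.01\beta$. Together with (2), this gives
$$\|x-z^+\|\le4.1\beta+1.1\omega,\qquad\omega^+\le4.1\beta+\omega/40.$$
So $\omega$ at least halves while it exceeds $10\beta$, and once it is at most $10\beta$ it stays so.

Every nonzero value of $\omega$ lies in one of at most $s$ intervals $[|o_i|,\sqrt s\,|o_i|]$ with $o_i\ne0$. A halving sequence visits each interval at most $s$ times. Hence $\omega\le10\beta$ after $s^2$ steps, and the next step has error at most $16\beta$. ∎

## 3. Reduction to finding heavy frequencies

A call $\mathrm{Find}(z,n)$ concerns the residual $r=x-z$. Samples of $f_r$ are obtained from samples of $f_x$ by subtraction. The call is *correct* if it returns $\hat r$ with
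$$\|\hat r-r\|_\infty\le\|r\|/\sqrt n.$$
A frequency $\xi$ is *heavy* if $|r_\xi|>\|r\|/\sqrt n$. There are at most $n$ heavy frequencies. The call is *admissible for $S$* if $S$ contains $\operatorname{supp}z$ and all heavy frequencies.

Put $n_*=4\cdot10^6k$.

**The algorithm.** Start with $T_0=\emptyset$ and $\tau_0=\infty$. Using one fitting sample throughout, compute for $t=0,1,\dots$
$$z_t=\mathrm{Fit}(T_t),\quad\rho_t=\rho(z_t),\quad\tau_{t+1}=\min\{\tau_t/2,\rho_t\},\quad n_t=\lceil16\rho_t^2/\tau_{t+1}^2\rceil,$$
$$\hat r=\mathrm{Find}(z_t,n_t),\qquad T_{t+1}=T_t\cup\{\xi:|\hat r_\xi|>\tfrac34\tau_{t+1}\}.$$
Stop with $T=T_t$ if any of the following occurs:

* $\rho_t=0$;
* $n_0+\dots+n_t>n_*$, checked before the call;
* $|T_{t+1}|>2k$;
* $t>I+\log_2k$, in the gradient variant only.

Finally, with independent randomness, compute $z=\mathrm{Fit}(T)$ and output the $5k$ largest entries of $z+\mathrm{Find}(z,n_*)$.

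**Proposition 4.** Let $S$ index the $\min\{2k,N\}$ largest entries of $x$. Suppose that:

* the event of Lemma 3 holds for $S$ in the loop, and for $T$ in the final step;
* every call in the loop that is admissible for $S$ is correct, and so is the final call.

Then $\|\hat x-x\|_\infty\le(\sigma_k(x)+\epsilon_0)/\sqrt k$.

*Proof.* Put $\sigma=\sigma_k(x)+\epsilon_0$, $\mu=\sigma/\sqrt k$ and $\beta_t=\|x_{T_t^c}\|$. Outside $S$ we have $|x_\xi|\le\mu$. Call round $t$ *active* if $\beta_t>30\sigma$. The active rounds form an initial segment. We show that they preserve
$$\{\xi:|x_\xi|>\tau_t\}\subseteq T_t\subseteq S.\tag{4}$$

Consider an active round satisfying (4), and let $r=x-z_t$. Lemma 3 gives
$$\beta_t\le\|r\|\le17\beta_t,\qquad\|r\|\le\rho_t\le3\|r\|.$$
In particular $\rho_t>0$. Since $\beta_t^2\le k\tau_t^2+\sigma^2$, we have $\tau_t\ge29\mu$, and hence $\tau_{t+1}\ge14\mu$. Also $16\le n_t\tau_{t+1}^2/\rho_t^2\le17$. Therefore
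$$\mu\le\tau_{t+1}/13\le\|r\|/\sqrt{n_t}\le\tau_{t+1}/4.$$
The call is thus admissible, and so correct. It adds every missing $\xi$ with $|x_\xi|>\tau_{t+1}$. It adds only frequencies with $|x_\xi|>\tau_{t+1}/2\ge\mu$. This preserves (4).

Next we bound the budget. Outside $T_t$ we have $|x_\xi|\le\min\{\tau_t,\beta_t\}\le2\tau_{t+1}$. The thresholds at least halve in each round. So, over the active rounds, each of the $k$ largest entries contributes at most $16/3$ to $\sum_t\beta_t^2/\tau_{t+1}^2$. Since $\tau_{t+1}\ge14\mu$, all other entries together contribute at most $k/147$. Hence
$$\sum_{t\text{ active}}n_t\le17\cdot51^2\cdot6k<n_*.$$
In the gradient variant, an active round also satisfies $14\cdot2^{-I}\|x\|/\sqrt k\le\tau_{t+1}\le3\cdot2^{-t}\|x\|$. This gives $t\le I+\log_2k$.

No stopping rule can therefore fire in an active round, and so $\|x_{T^c}\|\le30\sigma$. The final fit has error at most $481\sigma$. The final call then has coordinatewise error at most $\mu/4$. The $(5k+1)$-st largest entry of $x$ is at most $\mu/2$. Every discarded coordinate consequently has $|x_\xi|\le\mu/2+2(\mu/4)=\mu$. ∎

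There are $O(k)$ calls. It suffices that each call, and each of a constant number of other events, fails with probability $O(\delta_0)$, where $\delta_0=c\delta/k$ for a small constant $c$.

### Proof of Theorem 1A

Average $f_r(t)\overline{\chi_\xi(t)}$ over $16n$ fresh uniform points. By Chebyshev's inequality, this is within $\|r\|/\sqrt{2n}$ of $r_\xi$ with probability at least $7/8$. Take medians of the real and imaginary parts over $O(\log(N/\delta_0))$ such batches. A union bound over $\xi$ shows that this implements Find with failure probability $\delta_0$.

The parameters $n$ sum to at most $2n_*$, so $O(k\log(N/\delta))$ points suffice. Draw them in advance and read them in order. We call such a sequence a *tape*. Its unread entries are independent of everything read so far.

Each batch and each gradient step takes $O(1)$ FFTs, plus time linear in its sample size. The gradient variant has $O(I+\log k)$ rounds. This gives the stated time bounds. ∎

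The same estimator can be evaluated on a list of frequencies only, with $\hat r=0$ elsewhere. For B, C and D it therefore remains to **produce a short list containing every heavy frequency**. From now on $\delta=0.01$.

## 4. Searching many bits at a time

A *box* is a set $P=\prod_l\{0,\dots,w_l-1\}$ with widths of the form
$$w=(q_1,\dots,q_{i-1},w_i,1,\dots,1),\qquad1\le w_i\le q_i.$$
Its *labels* are the functions $\theta_\eta(h)=e(\sum_l\eta_lh_l/w_l)$ for $\eta\in P$. They form an orthonormal basis on $P$.

The label of $\xi$ is obtained by rounding each $w_l\xi_l/q_l$ to a nearest integer modulo $w_l$. Only coordinate $i$ loses correlation. Since $|\sin(\pi w\Delta)/(w\sin\pi\Delta)|\ge2/\pi$ for $|\Delta|\le1/(2w)$, the label $\theta$ of $\xi$ satisfies
$$|\langle\chi_\xi,\theta\rangle_P|\ge2/\pi.\tag{5}$$

Set $b=\lceil\log_2(n_*\log_22N)\rceil$ and $R=Cb$, for a large integer constant $C$. Double the widths one coordinate at a time, capping each at $q_i$, and take a subsequence. This gives boxes
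$$\{0\}=P_0\subset\dots\subset P_D=G,\qquad|P_{j+1}|/|P_j|\le2^{b+1},\qquad D\le1+(\log_2N)/b.$$
In particular,
$$RD=O(\log N).\tag{6}$$

Given the label of $\xi$ on $P_j$, there are at most $6\cdot2^b$ explicit possibilities for its label on $P_{j+1}$. We call them its *children*. Indeed, earlier coordinates are unchanged and later ones are free. If the width of coordinate $i$ grows from $w$ to $w'$, then $\eta_i'/w'$ is within $1/w$ of $\eta_i/w$ modulo 1. This leaves at most $3w'/w$ choices for $\eta'_i$.

A randomized test on a box is *good for $\xi$* if, for an absolute $c>0$ and a known $Z=\mathrm{poly}(n_*R)$:

1. it rejects the label of $\xi$ with probability at most $e^{-cR}$;
2. it accepts each label outside a fixed set of size $Z$ with probability at most $e^{-cR}$.

**Lemma 5.** Given independent tests on $P_1,\dots,P_D$ that are good for $\xi$, one can list at most $Z$ frequencies that include $\xi$, except with probability $\delta_0/n_*$. Only $\mathrm{poly}(k\log N)$ labels are tested.

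*Proof.* At each stage, test the children of the current labels and keep up to $Z$ accepted ones. These children are independent of the current test. Except with probability $D(6\cdot2^bZ+1)e^{-cR}$, the label of $\xi$ is always accepted and no tested label outside the fixed set is accepted. In that case no accepted label is discarded. The failure bound is at most $\delta_0/n_*$ for large $C$. Labels on $P_D$ are characters of $G$. ∎

By (6), it suffices to build good tests from $O(nR)$ samples shared by all labels. Both of our tests use the following statistic, which needs no norm estimate.

Let $F$ be a function on a finite probability space, and let $|\theta|\equiv1$. A *trial of length $L$* draws independent $h_1,\dots,h_L$. We say that $\theta$ *passes* if
$$\Big|\sum_iF(h_i)\overline{\theta(h_i)}\Big|^2>36V,\qquad V=\sum_i|F(h_i)|^2.$$

**Lemma 6.**

(a) If $\theta$ passes with probability less than $0.9$, then every decomposition $F=F'+F''$ satisfies
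$$|\langle F,\theta\rangle|\le80\big(\|F'\|_2/\sqrt L+\|F''\|_1\big).$$

(b) In an orthonormal family of such $\theta$, at most $L^4$ pass with probability greater than $0.1$. Call these *exceptional* for $(F,L)$.

*Proof.* (a) Let $\kappa$ be the expression in parentheses, and let $Y$ be the sample mean of $F\bar\theta$. Treating $F'$ and $F''$ separately gives $\mathbb E|Y-\langle F,\theta\rangle|\le2\kappa$ and $\mathbb E\sqrt V/L\le\kappa$. When $\theta$ does not pass,
$$|\langle F,\theta\rangle|\le|Y-\langle F,\theta\rangle|+6\sqrt V/L.$$
Taking expectations on this event gives $0.1|\langle F,\theta\rangle|\le8\kappa$.

(b) With $0/0=0$, define $K(h_1,h_2)=\mathbb E[F(h_1)\overline{F(h_2)}/V\mid h_1,h_2]$. Then $|K|\le1$. Expanding the square gives
$$\mathbb E\big[L^2|Y|^2/V\big]\le1+L^2|\langle K,\theta\otimes\bar\theta\rangle|.$$
The functions $\theta\otimes\bar\theta$ are orthonormal. By Bessel's inequality, the right side exceeds 2 for at most $L^4$ of them. All others pass with probability at most $2/36$. ∎

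## 5. The adaptive test: proof of Theorem 1B

Fix a box $P$. For an *anchor* $a\in G$, put $F_a(h)=f_r(a+h)$ on $P$. The signal may be concentrated on few anchors, at an unknown scale. We use a pilot sample to decide where to spend the remaining samples.

Take $M=4^J\in[2\cdot10^6n,\,8\cdot10^6n)$ and $L_j=M/4^j$. One *run* is as follows.

1. Draw $M$ uniform pairs $(a_i,h_i)\in G\times P$. Read $y_i=F_{a_i}(h_i)$, and put $V_0=\sum_i|y_i|^2$.
2. For each $i$ and each $0\le j<J$, independently select $(i,j)$ with probability
$$p_{ij}=\min\{1,\ 2^j(1/M+50|y_i|^2/V_0)\},$$
where again $0/0=0$.
3. For each selected pair, perform $30(j+1)$ trials of length $L_j$ on $F_{a_i}$. Accept a label if it passes a majority of the trials for some selected pair.

At most $51\cdot2^j$ pairs are selected at level $j$ in expectation. The expected number of samples is therefore at most
$$M+\sum_j51\cdot2^j\cdot30(j+1)M4^{-j}=O(n).$$
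If a run would exceed 100 times this bound, it stops and rejects all labels. This has probability at most $0.01$.

If a pass probability is at least $0.9$ or at most $0.1$, Hoeffding's inequality bounds the error of the level-$j$ majority by $10^{-4}4^{-j}$.

**Most labels are rejected.** Let $\pi_\theta$ be the probability that $\theta$ is exceptional for some $(F_{a_i},L_j)$. Then $\theta$ is accepted with probability at most
$$\pi_\theta+\sum_j51\cdot2^j\,10^{-4}4^{-j}\le\pi_\theta+0.02.$$
Lemma 6(b) gives $\sum_\theta\pi_\theta\le2M^5$. So all but $10M^5$ labels are accepted with probability at most $1/4$.

**Heavy labels are accepted.** The run is invariant under scaling, so assume $\|r\|=1$. Let $\theta$ be the label of a heavy $\xi$, and put $m(a)=|\langle F_a,\theta\rangle|$. The function $a\mapsto\langle F_a,\theta\rangle$ has Fourier coefficient $r_\xi\langle\chi_\xi,\theta\rangle$ at $\xi$. By (5),
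$$\mathbb E_am(a)>1/(2\sqrt n).\tag{7}$$

Let $j(a)$ be the largest $j\in\{0,\dots,J-1\}$ for which $\theta$ passes a length-$L_j$ trial on $F_a$ with probability at least $0.9$. Define
$$p(a,h)=\min\{1,\ 2^{j(a)}(1+|F_a(h)|^2)/M\},$$
with $p(a,h)=0$ if $j(a)$ does not exist. Put $\Lambda=M\,\mathbb E_{a,h}p$. We claim that $\Lambda>4$.

If $j(a)$ does not exist, Lemma 6(a) gives $m(a)\le80\|F_a\|_2/\sqrt M$.

Otherwise put $j=j(a)$. The pass probability at length $L_{j+1}$ is below $0.9$. This includes the case $j+1=J$, because a trial of length 1 never passes. Let $F_a''$ be the part of $F_a$ where $p=1$, and let $F_a'$ be the rest. Since $2^j\le M$,
$$2^{j+1}\|F_a'\|_2\le2^j(1+\|F_a'\|_2^2)\le M\,\mathbb E_hp(a,h).$$
Lemma 6(a) now gives
$$m(a)\le80\big(\sqrt M\,\mathbb E_hp(a,h)+\|F_a''\|_1\big).$$
By Cauchy–Schwarz, $\mathbb E_{a,h}[|F_a(h)|\mathbf 1_{p=1}]\le\sqrt{\Pr[p=1]}\le\sqrt{\Lambda/M}$. Averaging both cases over $a$ yields
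$$\mathbb E_am(a)\le80(1+\Lambda+\sqrt\Lambda)/\sqrt M.$$
If $\Lambda\le4$, the right side is at most $560/\sqrt M$, contradicting (7). This proves the claim.

Implement step 2 by comparing independent uniform variables $U_{ij}\in[0,1]$ with $p_{ij}$. The $M$ events "$j(a_i)$ exists and $U_{i,j(a_i)}<p(a_i,h_i)$" are independent. Each has probability $\Lambda/M$, so one occurs with probability at least $1-e^{-4}$.

With probability at least $0.98$ we have $V_0\le50M$. In that case $p_{i,j(a_i)}\ge p(a_i,h_i)$, so the corresponding pair is selected. Allowing for majority error and early stopping, $\theta$ is accepted with probability greater than $3/4$.

The majority of $R$ runs is therefore good for every heavy $\xi$, and it uses $O(nR)$ samples. Lemma 5 and (6) implement Find with $O(n\log N)$ samples in time $\mathrm{poly}(k\log N)$. Proposition 4 completes the proof. ∎

## 6. The nonadaptive test: proof of Theorem 1C

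Fix $x$ and a set $S$ with $|S|\le n_*$. We draw one sample set that serves any sequence of calls with $\sum n\le n_*$, and answers those admissible for $S$ correctly. The final call of the algorithm uses an independent copy, with $x$ replaced by its residual and $S$ by its heavy set.

Let $\ell=\lceil C'\log_2n_*\rceil$ for a large constant $C'$. Draw uniform $g_1,\dots,g_\ell\in G$, and draw $R$ uniform anchors for each box. These *seeds* are reused in all calls, so we need an event that covers every possible residual.

Write $u\cdot g=\sum_lu_lg_l$. Define $\alpha(\xi)\in(\mathbb R/\mathbb Z)^\ell$ by $\chi_\xi(g_l)=e(\alpha_l(\xi))$. Say that $\alpha$ is *close to $\xi$* if $\|\alpha-\alpha(\xi)\|_\infty\le1/(20\ell)$, with distances taken modulo 1. On $P\times\{0,1\}^\ell$ define
$$F_{a,\alpha}(h,u)=f_r(a+h+u\cdot g)\,e(-\alpha\cdot u).$$
The labels, viewed as functions of $h$ alone, remain orthonormal on this space.

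**Lemma 7.** Except with probability $2\delta_0$ over the seeds, the following holds. For each $\xi\in S$ and each box, at least $0.9R$ of its anchors satisfy
$$\|F_{a,\alpha}\|_2\le12\|r\|,\qquad|\langle F_{a,\alpha},\theta\rangle|\ge0.6|r_\xi|-0.1\|r\|/\sqrt{n_*}.$$
Here $\theta$ is the label of $\xi$. The bounds hold simultaneously for all $\alpha$ close to $\xi$ and all $r=x-z$ with $\operatorname{supp}z\subseteq S$.

*Proof.* For $E\subseteq[\ell]$, put $u_E=\prod_{l\in E}u_l$ and $c_E(\zeta)=\mathbb E_u[\chi_\zeta(u\cdot g)u_E]$. For $u\ne u'$, the element $(u-u')\cdot g$ is uniform in $G$. Hence $\mathbb E_g|c_E(\zeta)|^2\le2^{-\ell}$ for $\zeta\ne0$.

Let $\mathcal V_\xi$ consist of the coordinate vectors indexed by $S\setminus\{\xi\}$, together with $x_{S^c}/\|x_{S^c}\|$ if $x_{S^c}\neq0$. Apart from its $\xi$ entry, every residual is a combination of these vectors with coefficients of modulus at most $\|r\|$. Define
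$$X_\xi=\sum_{v\in\mathcal V_\xi}\sum_E(3\ell)^{-|E|}\Big(\sum_\zeta|v_\zeta|^2|c_E(\zeta-\xi)|^2\Big)^{1/2}.$$
Since $\sum_E(3\ell)^{-|E|}<2$, we have $\mathbb E_gX_\xi\le2n_*2^{-\ell/2}$. For large $C'$, Markov's inequality gives $X_\xi\le10^{-3}/\sqrt{n_*}$ for all $\xi\in S$, except with probability $\delta_0$. Fix such a $g$.

For $\alpha$ close to $\xi$,
$$e(-\alpha\cdot u)=\overline{\chi_\xi(u\cdot g)}\prod_l(1+\epsilon_lu_l),\qquad|\epsilon_l|\le1/(3\ell).$$
Expand the product. The frequencies other than $\xi$ contribute at most $\|r\|Y(a)$ to $|\langle F_{a,\alpha},\theta\rangle|$, where
$$Y(a)=\sum_{v\in\mathcal V_\xi}\sum_E(3\ell)^{-|E|}\Big|\sum_\zeta v_\zeta\chi_\zeta(a)\langle\chi_\zeta,\theta\rangle_P\,c_E(\zeta-\xi)\Big|.$$
This quantity does not depend on $z$ or $\alpha$. Parseval's identity in $a$ gives $\mathbb E_aY\le X_\xi$. So $Y(a)\le0.1/\sqrt{n_*}$ with probability at least $0.99$. By (5), the contribution of $\xi$ itself has modulus at least $(2/\pi)\cos(\pi/10)|r_\xi|\ge0.6|r_\xi|$.

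For the norm bound, consider the Gram matrix of the functions $u\mapsto\chi_\zeta(u\cdot g)$, $\zeta\in S$. The terms $E=\emptyset$ of $X_\xi$ bound its off-diagonal row sums, so it has norm at most 2. Thus $r_S$ contributes at most $\sqrt2\|r\|$ to $\|F_{a,\alpha}\|_2$ at every anchor. By Markov's inequality, the fixed vector $x_{S^c}$ contributes at most $10\|x_{S^c}\|\le10\|r\|$ with probability at least $0.99$.

Each anchor therefore satisfies both bounds with probability at least $0.98$. Hoeffding's inequality and a union bound over $\xi$ and the boxes finish the proof. ∎

For a given $\alpha$, the test performs one fresh trial of length $L=4\cdot10^6n$ on $F_{a,\alpha}$ at each anchor. It accepts the labels that pass a majority of the trials.

Condition on the seeds and on all earlier calls. Suppose the call is admissible, $\xi$ is heavy, and $\alpha$ is close to $\xi$. At each anchor given by Lemma 7,
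$$|\langle F_{a,\alpha},\theta\rangle|\ge\|r\|/(2\sqrt n)>80\|F_{a,\alpha}\|_2/\sqrt L.$$
By Lemma 6(a), the label of $\xi$ passes an expected fraction of at least $0.81$ of the trials. By Lemma 6(b), all but $RL^4$ labels pass each trial with probability at most $0.1$. Hoeffding's inequality shows that the test is good for $\xi$.

Now suppose we have a set $\mathcal A$, chosen before these trials, that contains a point close to each heavy frequency. Run the search of Lemma 5 for every $\alpha\in\mathcal A$, **using the same samples**, and take the union of the lists. Only one search per heavy frequency has to succeed, so the failure probability is at most $\delta_0$. The time is $|\mathcal A|\,\mathrm{poly}(k\log N)$.

To make this nonadaptive, give each anchor a tape of $4\cdot10^6n_*$ independent pairs $(h,u)$. Successive calls read successive parts of each tape. By (6), the total is $O(kRD)=O(k\log N)$ samples.

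For C, take $\mathcal A$ to be the grid of spacing $1/(10\ell)$. It has $(10\ell)^\ell=k^{O(\log\log k)}$ points. If $G$ has exponent $q$, the grid of spacing $1/q$ contains every $\alpha(\xi)$ and has $q^\ell$ points. This is $\mathrm{poly}(k)$ for bounded $q$. ∎

## 7. A small candidate set: proof of Theorem 1D

We construct $\mathcal A$ in time $\mathrm{poly}(k\log N)$, using a number of extra samples that does not depend on $N$. Condition on $g$. For the analysis, normalize $\|r\|=1$ and put $\gamma=1/(40\sqrt n)$. The algorithm only ranks scores, so it does not need this normalization.

### A score

We use the multiscale sampling pattern of [CL26]. Let $E\subseteq[\ell]$, and let $u\in\mathbb Z^E$ have any finitely supported distribution. For $\alpha\in(\mathbb R/\mathbb Z)^E$, put
$$m_\alpha(a)=|\mathbb E_uf_r(a+u\cdot g)e(-\alpha\cdot u)|.$$

Take a power of two $M\in[10^7n,\,2\cdot10^7n)$. For each $y\in\{1,2,4,\dots,M\}$, draw $y$ fresh uniform anchors. At each anchor, form three independent empirical means of $f_r(a+u\cdot g)e(-\alpha\cdot u)$, each of length $M/y$. Let $Y$ be the median of their moduli. The *score* of $\alpha$ is the maximum of $Y/y$ over all anchors at all levels.

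**Lemma 8.** If $\mathbb E_am_\alpha\ge1/(2\sqrt n)$, the score exceeds $\gamma$ with probability at least $0.9$. If $\mathbb E_am_\alpha^2\le\gamma^2/100$, in which case we call $\alpha$ *light*, the score is at most $\gamma$ with probability at least $0.9$.

*Proof.* Call an anchor inaccurate if $|Y-m_\alpha(a)|>\gamma y/2$. Put $\kappa(a)=4\mathbb E_u|f_r(a+u\cdot g)|^2/(\gamma^2M)$. An inaccurate anchor needs two inaccurate means. By Chebyshev's inequality, this has conditional probability at most $3\min\{1,\kappa^2/y^2\}$.

For dyadic $y$, we have $\sum_yy\min\{1,\kappa^2/y^2\}\le4\kappa$. The expected number of inaccurate anchors is therefore at most $48/(\gamma^2M)<0.01$.

In the first case, use $\min\{s,M\}\ge s-s^2/M$ and $\mathbb Em_\alpha^2\le1$ to get
$$\sum_yy\Pr[m_\alpha\ge2\gamma y]\ge\mathbb E\min\Big\{\frac{m_\alpha}{4\gamma},M\Big\}-\frac12\ge5-\frac1{16\gamma^2M}-\frac12>4.$$
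So some anchor has $m_\alpha\ge2\gamma y$ with probability at least $1-e^{-4}$.

In the second case, some anchor has $m_\alpha>\gamma y/2$ with probability at most $\sum_y4\mathbb Em_\alpha^2/(\gamma^2y)\le0.08$. Both claims follow. ∎

### Merging lists

Choose $H$ with $2^H=\Theta(\log^2\ell)$. Split $[\ell]$ into $2^H$ blocks of size at most $\lceil\ell/2^H\rceil$, and place them at the leaves of a complete binary tree. Put
$$\Delta_j=(81\ell^2)^{j-H}/(20\ell).$$
At a node of height $j$ with index set $E$, we compute a list containing a point within $\Delta_j$ of $\alpha(\xi)_E$ for every heavy $\xi$. The list at the root is the required $\mathcal A$.

At a leaf, use a full grid. The logarithm of its size is $O(H\log\ell\,(1+\ell/2^H))=O(\ell)$, so it has $\mathrm{poly}(k)$ points.

At height $j+1$, the candidates are the concatenations of points from the two child lists. Put $W=\lfloor1/(20\ell^2\Delta_j)\rfloor\ge1$. Independently for each $l\in E$, let $u_l$ be a sum of $\ell$ independent uniform elements of $\{0,\dots,W-1\}$. Then $\psi(\beta)=\mathbb E\,e(\beta\cdot u)$ satisfies
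$$|\psi(\beta)|\ge\tfrac12\ \text{ if }\|\beta\|_\infty\le\Delta_j,\qquad|\psi(\beta)|\le2^{-\ell}\ \text{ if }\|\beta\|_\infty\ge1/W.$$
The first bound holds because $|\beta\cdot u|\le1/20$. The second follows from the geometric sum formula.

The function of $a$ whose modulus is $m_\alpha(a)$ has Fourier coefficients $r_\zeta\,\psi(\alpha(\zeta)_E-\alpha)$. This has two consequences.

* A candidate within $\Delta_j$ of $\alpha(\xi)_E$, for a heavy $\xi$, has $\mathbb Em_\alpha\ge1/(2\sqrt n)$.
* Suppose that $Z'$ non-light candidates have pairwise distances greater than $2/W$. Each $\alpha(\zeta)_E$ is within $1/W$ of at most one of them. By Parseval, $Z'\gamma^2/100\le1+Z'4^{-\ell}$. For large $C'$, this gives $Z'\le Z_0:=200/\gamma^2=O(n)$.

Give each candidate the median of $O(\log k)$ independent scores, with samples shared by all candidates. There are $\mathrm{poly}(k)$ candidates in the whole tree, and those at a node are independent of that node's samples. So all conclusions of Lemma 8 hold for these medians, except with probability $\delta_0$.

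Scan the candidates in decreasing order of median score. Keep a candidate if it is more than $2/W$ from all those already kept, and stop once $Z_0$ have been kept.

Consider a candidate within $\Delta_j$ of $\alpha(\xi)_E$ for a heavy $\xi$. It and all its predecessors have scores above $\gamma$, so none is light. By the packing bound, it is either kept or within $2/W$ of a kept point. Since $\Delta_j+2/W\le81\ell^2\Delta_j=\Delta_{j+1}$, the induction is complete.

### Sample count

For each node, each repetition and each dyadic length $w\le2\cdot10^7n_*$, draw a tape of blocks. A block consists of an anchor and $3w$ offsets. A call reads $M/w$ blocks if $w\le M$, and none otherwise.

The values of $M$ sum to at most $2\cdot10^7n_*$, so each tape needs $O(k)$ samples. There are $O((\log\log k)^2\log^2k)$ tapes. Adding the samples of Section 6 proves D. ∎

## 8. Proof of Theorem 2

Let the values $f_w(t)$ be independent circular complex Gaussians of variance $\nu$. Then the coefficients $w_\xi$ are independent circular complex Gaussians of variance $\nu/N$, and $\mathbb E\|w\|^2=\nu$.

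**Lemma 9.** Let $\Xi$ be uniform on $M\geq 2$ frequencies, and let $\Xi$, $w$ and a function $h$ be independent. An algorithm that knows $h$ and takes $m$ adaptive samples of $h+\chi_\Xi+f_w$ identifies $\Xi$ with probability at most $(m/\nu+\ln2)/\ln M$.

*Proof.* Condition on $h$ and on the algorithm's coins. Let $P_\xi$ be the law of the transcript given $\Xi=\xi$. Let $P_*$ be its law on input $h+f_w$. Whichever new point $t$ is queried, it adds $|\chi_\xi(t)|^2/\nu=1/\nu$ to the relative entropy. The chain rule gives $D(P_\xi\|P_*)\le m/\nu$. The mutual information between $\Xi$ and the transcript is at most the average of these quantities. Apply Fano's inequality. ∎

Write $\mathbf 1_\xi$ for the coordinate vector at $\xi$.

**(a)** First suppose $k\le N/\ln N$. Take $x=\mathbf 1_\Xi+w$, with $\Xi$ uniform in $G$ and $\nu=k/1000$. Then
$$\Pr[\|w\|>\sqrt k/4]\le0.016,\qquad\Pr[\|w\|_\infty>1/8]\le Ne^{-N/(64\nu)}\le N^{-14}.$$
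Outside these events, (1) gives $\|\hat x-\mathbf 1_\Xi\|_\infty\le3/8$. So the largest entry of $\hat x$ identifies $\Xi$ with probability at least $0.6$. By Lemma 9,
$$m\ge\nu(0.6\ln N-\ln2)=\Omega(k\log N).$$
For larger $k$, guarantee (1) implies the same guarantee for sparsity $\lfloor N/\ln N\rfloor$. This gives $m=\Omega(N)$.

**(b)** Take $k$ disjoint blocks of $M=\lfloor N/k\rfloor\ge32$ frequencies. Choose $\Xi_i$ independently and uniformly in block $i$. Put
$$x^0=\sum_i\mathbf 1_{\Xi_i},\qquad x=x^0+w,\qquad\nu=\frac{k}{24(C+1)^2}.$$
With probability at least $1/2$, the algorithm succeeds and $\|w\|^2\le6\nu$. In that case $\|\hat x-x^0\|^2\le(C+1)^2\|w\|^2\le k/4$.

Decode each block by the largest entry of $\hat x$ in it. A wrong block contributes at least $1/2$ to this squared error, so at least half the blocks are right. Some fixed block is therefore decoded correctly with probability at least $1/4$.

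Apply Lemma 9 to that block, revealing the other $k-1$ characters as $h$. This gives
$$m\ge\nu(\tfrac14\ln M-\ln2)\ge\tfrac{\nu}{20}\ln M=\Omega_C(k\log(N/k)).\qquad∎$$
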